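\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\B{\mathcal B}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\eps}{\varepsilon}

\title[Absolute continuity and singularity for 3D Navier--Stokes]
{Absolute continuity and singularity of the stationary solutions of the
3D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}:
We study the three dimensional Navier--Stokes equations on the torus, driven by a
noise which is white in time and acts on the Fourier mode $k$ with an amplitude
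proportional to $|k|^{-s}e^{-\alpha|k|^\beta}$. We ask whether the law of a
stationary solution is equivalent to the Gaussian invariant measure of the Stokes
equations.

We first prove that it is, for every power law noise with paths in $H^1$ and for
every Gevrey noise with $\beta<1/2$. We then prove that the exponent $1/2$ is
sharp. For $1/2\le\beta<1$ the two measures are mutually singular, and the whole
velocity field can be recovered from its modes above any given frequency.

The results hold for every viscosity and every Leray--Hopf solution, without any
uniqueness or Markov assumption. For solutions which are not stationary, they hold
at almost every time.

\section*{Introduction}

The subject of this article is the system
\begin{equation}\label{NS}
\left\{
\begin{array}{l}
dX-\nu\Delta X\,dt+(X\cdot\nabla)X\,dt+\nabla\varpi\,dt=f\,dt+Q\,dW,\\[3pt]
\operatorname{div}X=0,\qquad \int_{\T^3}X\,dx=0,
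\end{array}
\right.
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$. Here $X$ is the velocity, $\varpi$ the pressure, $\nu>0$
the viscosity and $f$ a smooth deterministic force. The process $W$ is a
cylindrical Wiener process, and $Q$ multiplies the Fourier mode $k$ by $q(|k|)$,
where
$$
q(\rho)=q_0\,\rho^{-s}e^{-\alpha\rho^\beta},\qquad q_0>0 .
$$

Global weak solutions of \eqref{NS} exist, and so do stationary ones \cite{FG}.
We do not suppose that they are smooth or unique, so there may be several
stationary laws $\mu$. If the nonlinear term and $f$ are removed, there is only
one. It is a Gaussian measure $\gamma$ with independent Fourier modes.

We ask whether $\mu$ is equivalent to $\gamma$. This is a precise form of the idea
that, far enough in the dissipation range, the modes of a randomly forced fluid
behave like those of the linear equation. A positive answer identifies all the
almost sure properties of the velocity field at a given time. It also shows that
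they do not depend on how solutions are continued after a singularity. Girsanov's
theorem does not answer the question directly, because the nonlinear term is too
rough to belong to the range of $Q$.

Absolute continuity with respect to the Gaussian measure was studied for
reaction--diffusion and Burgers equations in \cite{DPD04}. For the two dimensional
Navier--Stokes equations, Mattingly and Suidan \cite{MS} obtained equivalence after
adding a hyperviscosity; their time-shifted Girsanov method is developed in
\cite{MRS}. The two dimensional problem without hyperviscosity was solved recently
by Coe, Hairer and Tolomeo \cite{CHT}, for a power law noise.

Less is known in dimension three. Hyperviscous equations are treated in \cite{Fe}.
For \eqref{NS} itself, finite dimensional projections of the solutions have
densities \cite{DR}. For a power law noise one can also select Markov solutions
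with a unique invariant measure \cite{DPD03}, and the invariant measures of
different Markov selections are equivalent to one another \cite{Ro08}. We are not
aware of any result which compares $\mu$ with $\gamma$ for \eqref{NS}.

We first prove that $\mu$ and $\gamma$ are equivalent when $\alpha=0$ and $s>5/2$,
and also when $\alpha>0$ and $0<\beta<1/2$ (Theorem \ref{ThEq}). Then, by a
different argument, we prove that they are mutually singular when $\alpha>0$ and
$1/2\le\beta<1$ (Theorem \ref{ThSing}). Thus a smoother noise can make the solution
less Gaussian. In both regimes, all the stationary Leray--Hopf solutions have
equivalent laws (Corollary \ref{CorEq}).

Our starting point is the idea of Odasso \cite{Od}, which builds on Foias and Temam
\cite{FT}. A Gevrey norm whose radius grows with time is controlled, on a short
random interval and uniformly in the Galerkin approximation, by the $H^1$ norm at
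one instant. Since the energy inequality provides many such instants, this gives
information at a fixed time without global regularity. We stop the growth of the
weight, frequency by frequency, when it reaches the weight of the noise. It follows
that the solution has the regularity of $\gamma$ on a short interval ending at the
time of observation. Both questions can be decided on that interval.

For the equivalence, we borrow from \cite{CHT} the idea of a comparison with a
twisted nonlinear equation which preserves $\gamma$. We carry it out with a singular
feedback, as in the couplings by change of measure of \cite{Wa}. For the
singularity, we compute the correlations which the large scale strain creates
between neighbouring high modes. Divergent statistics of high modes are a usual
tool for proving singularity, see for instance \cite{HKN}.

We do not treat analytic noise ($\beta=1$), degenerate noise, or power laws with
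$s\le5/2$. We make no claim on the uniqueness of $\mu$.

\section{Notations}

The torus carries the normalized Lebesgue measure. All vector fields are real,
divergence free and of mean zero, and all frequencies range over
$\Z^3\setminus\{0\}$. We write $x_k$ for the Fourier coefficients of $x$. For
$m\in\R$, the space $H^m$ is defined by the norm
$$
\norm{x}_m^2=\sum_k|k|^{2m}|x_k|^2 .
$$
We set $H=H^0$, $\abs\cdot=\norm\cdot_0$, $\norm\cdot=\norm\cdot_1$ and
$A=-\Delta$. The projection onto the modes $|k|\le N$ is $P_N$, and
$P_N^\perp=I-P_N$. The orthogonal projection of $\mathbb C^3$ onto $k^\perp$ is
$\pi_k$. The product $a\cdot b=\sum a_ib_i$ involves no conjugation.

The Leray projection $B(x,y)$ of $(x\cdot\nabla)y$ is given by
\begin{equation}\label{defB}
B(x,y)_k=i\sum_{j+l=k}(x_j\cdot l)\,\pi_ky_l ,
\qquad x_j\cdot l=x_j\cdot k ,
\end{equation}
and satisfies $(B(x,y),y)=0$. We set
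$$
\Lambda(\rho)=\frac{\sqrt{2\nu}\,\rho}{q(\rho)}
=\frac{\sqrt{2\nu}}{q_0}\,\rho^{s+1}e^{\alpha\rho^\beta},
\qquad \Lambda(k)=\Lambda(|k|),
$$
and we also denote by $\Lambda$ the corresponding Fourier multiplier. The measure
$\gamma$ is the centered Gaussian measure on $H$ with covariance $\Lambda^{-2}$. In
other words, $\Lambda x$ is a white noise under $\gamma$.

The following is assumed throughout the article.

\begin{Hypothesis}\label{Hyp}
We have $\Lambda f\in H$, and one of the following holds:
$$
\text{\rm(a)}\ \ \alpha=\beta=0,\ \ s>5/2;\qquad\quad
\text{\rm(b)}\ \ \alpha>0,\ \ 0<\beta<1,\ \ s\in\R .
$$
\end{Hypothesis}

In case (a), the condition on $s$ means that $QW$ has paths in $H^1$.

We fix two exponents $\sigma$ and $\theta$. In case (a) we take
$\sigma=\frac32+\delta_0$ and $\theta=\frac12-2\delta_0$, where
$0<4\delta_0<\min(1,s-\frac52)$. In case (b) we take $\theta=\beta$ and
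$\sigma\in(\frac32,2)$, with $\sigma<2-\beta$ if $\beta<\frac12$. In both cases
\begin{equation}\label{exponents}
\tfrac32<\sigma<2,\qquad \beta\le\theta<1,\qquad
\sigma+\theta<2\ \text{ if }\ \beta<\tfrac12 ,
\end{equation}
and $\norm x_2\le C\norm{\Lambda x}_{-\sigma}$. Constants may depend on $\nu$, $q$,
$f$, $\sigma$ and $\theta$, but never on $N$.

Enlarging the probability space if necessary, let $\zeta$ be the solution of
$$
d\zeta+\nu A\zeta\,dt=\sqrt{2\nu A}\,dW
$$
started from an independent white noise. It is a stationary Gaussian process. Its
modes attached to different pairs $\{k,-k\}$ are independent, and
\begin{equation}\label{cov}
\E\big[\zeta_k(r)\otimes\overline{\zeta_l(t)}\big]
=1_{k=l}\,e^{-\nu|k|^2|t-r|}\,\pi_k .
\end{equation}
Each $\zeta_k$ is a unit Ornstein--Uhlenbeck process run at speed $\nu|k|^2$.
Dividing $[0,t]$ into intervals of length $(\nu|k|^2)^{-1}$, we get
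$\E\sup_{[0,t]}|\zeta_k|^m\le C_{m,t}|k|^2$ for all $m\ge1$. Taking $m$ large and
summing over $k$ gives, almost surely,
\begin{equation}\label{zeta}
\sup_k\ \sup_{0\le r\le t}|k|^{-\eps}|\zeta_k(r)|<\infty
\qquad\text{for all }\eps>0,\ t>0 .
\end{equation}
In particular $\zeta$ is continuous in $H^{-\sigma}$. The stochastic convolution is
$$
Z(t)=\int_0^te^{-\nu(t-r)A}Q\,dW(r)
=\Lambda^{-1}\big(\zeta(t)-e^{-\nu tA}\zeta(0)\big).
$$

\begin{Definition}
Let $W$ be a cylindrical Wiener process on $H$ for a filtration $(\mathcal F_t)$.
A Leray--Hopf solution of \eqref{NS} is an adapted process $X$ with the following
almost sure properties. Its path is weakly continuous in $H$ and belongs to
$L^2_{loc}([0,\infty);H^1)$. The difference $Y=X-Z$ solves
$$
\partial_tY+\nu AY+B(X,X)=f
$$
in the sense of distributions. For almost every $t_0$ and all $t\ge t_0$,
\begin{equation}\label{energy}
\tfrac12\abs{Y(t)}^2+\nu\int_{t_0}^t\norm Y^2dr\le
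\tfrac12\abs{Y(t_0)}^2+\int_{t_0}^t\big(f-B(X,Z),Y\big)dr .
\end{equation}
\end{Definition}

This is the usual pathwise energy inequality, see \cite{FR,Ro10}. It is satisfied
by the limits of Galerkin approximations, and in particular by the stationary
solutions obtained in this way. We denote by $\mu_t$ the law of $X(t)$ on $H$. Of
stationarity we shall only use that $\mu_t=\mu$ does not depend on $t$.

A time $t_0$ from which \eqref{energy} holds is called an energy time of the path.
By Fubini's theorem, almost every $t_0$ is an energy time with probability one.

The Galerkin approximation of $X$ from time $t_0$ is $X_N=Y_N+P_NZ$, where
\begin{equation}\label{Gal}
\partial_tY_N+\nu AY_N+P_NB(X_N,X_N)=P_Nf,\qquad Y_N(t_0)=P_NY(t_0).
\end{equation}
By the energy identity, it is defined for all $t\ge t_0$.

\section{Gevrey regularity at fixed time}

\subsection{Statement of the result}

We say that a deterministic time $t>0$ is \emph{regular} for $X$ if, almost surely,
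there exists $\delta>0$ such that
$$
\sup_{t-\delta\le r\le t}\norm{\Lambda X(r)}_{-\sigma}<\infty .
$$

\begin{Theorem}\label{ThReg}
For every Leray--Hopf solution, almost every $t>0$ is regular.
\end{Theorem}

This is a version of Leray's structure theorem; see \cite{FR,Ag} for the singular
times of stochastic equations. What matters here is the norm. In case (b), the
radius of the Gevrey class is that of the noise, whereas in \cite{Od} it is random.
On the other hand, we prove no moment estimate.

\subsection{Estimates of the nonlinear term}

In the variable $\xi=\Lambda X$, the nonlinear term and its twisted version are
$$
\B(a,b)=\Lambda B(\Lambda^{-1}a,\Lambda^{-1}b),\qquad
\widetilde\B(a,b)=B(\Lambda^{-1}a,b).
$$

Let $1\le n\le n'$ and $1\le\rho\le n+n'$. By concavity,
$(n+n')^\beta\le n'^\beta+\beta n^\beta$. Moreover $\Lambda$ is increasing for
large arguments, so $\Lambda(\rho)\le C\Lambda(n+n')$. Hence
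\begin{equation}\label{weight}
\frac{\Lambda(\rho)}{\Lambda(n)\Lambda(n')}
\le Cn^{-s-1}e^{-\alpha(1-\beta)n^\beta}\le Cn^{-\varkappa},
\qquad \varkappa=2\sigma+1-\theta+\beta .
\end{equation}
In case (b), this holds with any exponent in place of $\varkappa$.

\begin{Lemma}\label{LemB}
We have
$$
\norm{\B(a,b)}_{-\sigma-1}+\|\widetilde\B(a,b)\|_{-\sigma-1}
+\|\B(a,b)-\widetilde\B(a,b)\|_{-\sigma-\theta}
\le C\norm a_{-\sigma}\norm b_{-\sigma}.
$$
\end{Lemma}

\begin{proof}
For $j+l=k$, set $n=\min(|j|,|l|)$. We first claim that
\begin{equation}\label{kernel}
|c_k|\le|k|^m\sum_{j+l=k}n^{-2\sigma}|a_j||b_l|
\quad\text{implies}\quad
\norm c_{-\sigma-m}\le C\norm a_{-\sigma}\norm b_{-\sigma}.
\end{equation}
Indeed, $\max(|j|,|l|)\le n+|k|$ gives
$$
|k|^{-\sigma}n^{-2\sigma}|j|^\sigma|l|^\sigma
\le C\big(|j|^{-\sigma}+|l|^{-\sigma}+|k|^{-\sigma}\big).
$$
Since $\sigma>3/2$, the sequence $|k|^{-\sigma}$ is square summable. The claim
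follows from the Young and Cauchy--Schwarz inequalities.

By \eqref{defB} and \eqref{weight}, the kernels of $\B$ and $\widetilde\B$ are
bounded by $C|k|n^{-\varkappa}\le C|k|n^{-2\sigma}$. This gives the first two
estimates. The kernel of $\B-\widetilde\B$ is bounded by
$$
\mathcal K=\min(|k|,|l|)\,\frac{|\Lambda(k)-\Lambda(l)|}{\Lambda(j)\Lambda(l)} .
$$
If $|l|\le2|j|$, then $\min(|k|,|l|)\le|k|^\theta(2n)^{1-\theta}$, and
\eqref{weight} gives $\mathcal K\le C|k|^\theta n^{-2\sigma}$.

If $|l|>2|j|$, then $n=|j|\le|k|$, and $|k|$ is comparable to $|l|$. We use the
mean value theorem, the bound $|\Lambda'(\rho)|\le C\rho^{\beta-1}\Lambda(\rho)$ and
\eqref{weight}. This yields
$$
\mathcal K\le C|k|^\beta n^{1-\varkappa}
=C|k|^\beta n^{\theta-\beta}n^{-2\sigma}\le C|k|^\theta n^{-2\sigma}.
$$
We conclude by \eqref{kernel} with $m=\theta$.
\end{proof}

\subsection{Estimates of the Galerkin approximations}

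The two lemmas of this subsection concern a fixed path.

\begin{Lemma}\label{LemG}
Assume that $\norm{Y(t_0)}\le R$ and that $\norm{\Lambda Z}_{-\sigma}\le R$ on
$[t_0,t_0+1]$. There exists $T=T(R)\in(0,1]$ such that, for all $N$ and all
$t_1\in(0,T)$,
$$
\sup_{[t_0,t_0+T]}\norm{X_N}\le C_R,\qquad
\sup_{[t_0+t_1,t_0+T]}\norm{\Lambda X_N}_{-\sigma}\le C_{R,t_1}.
$$
\end{Lemma}

\begin{proof}
We translate time so that $t_0=0$. For $\rho$ larger than some $\rho_0$, the
function
$$
\omega(\rho)=\log\big(\rho^{-2-\sigma}\Lambda(\rho)\big)
$$
is increasing and concave, and satisfies $\omega(\rho)\ge\rho\,\omega'(\rho)$. We
redefine it on $[0,\rho_0]$ as the linear function which joins $0$ to
$\omega(\rho_0)$. Then $\omega$ is concave and increasing on $[0,\infty)$, with
$\omega(0)=0$ and $\omega(\rho)=o(\rho)$. The norm $\|e^{\omega(A^{1/2})}x\|_2$ is
equivalent to $\norm{\Lambda x}_{-\sigma}$. We set
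$$
\omega_t(\rho)=\min\big(\nu t\rho,\omega(\rho)\big),\qquad
[x]_m=\big\|e^{\omega_t(A^{1/2})}x\big\|_m .
$$

The function $\omega_t$ is concave, increasing and vanishes at $0$ for $t>0$.
Therefore $\omega_t(|j+l|)\le\omega_t(|j|)+\omega_t(|l|)$. As in \cite{FT}, we apply
H\"older's inequality in $L^6\times L^3$ and the Sobolev inequalities to the
functions with Fourier coefficients $e^{\omega_t(|k|)}|x_k|$ and
$|k|e^{\omega_t(|k|)}|x_k|$. This gives
$$
[B(x,x)]_0\le C[x]_1[x]_{3/2}.
$$
Since $\partial_t\omega_t(\rho)\le\nu\rho$, we deduce from \eqref{Gal} that, for
almost every $t\le1$,
$$
\frac12\frac d{dt}[Y_N]_1^2+\nu[Y_N]_2^2
\le\nu[Y_N]_{3/2}^2+C\big(1+[X_N]_1[X_N]_{3/2}\big)[Y_N]_2 .
$$
We have $[Z]_2\le CR$ and $[Y_N]_{3/2}^2\le[Y_N]_1[Y_N]_2$. By Young's inequality,
$y=1+[Y_N]_1^2$ satisfies
$$
y'+\nu[Y_N]_2^2\le C_R\,y^3,\qquad y(0)\le1+R^2 .
$$
Thus $(y^{-2})'\ge-2C_R$. For $T=T(R)$ small, we obtain $y\le2(1+R^2)$ on $[0,T]$
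and $\int_0^T[Y_N]_2^2\,dt\le C_R$. This proves the first estimate.

For $t\ge t_1/2$ we have $\omega_t\ge\omega-C_{t_1}$, because
$\omega(\rho)=o(\rho)$. Hence $w=1+\norm{\Lambda Y_N}_{-\sigma}^2$ satisfies
$\int_{t_1/2}^Tw\,dt\le C_{R,t_1}$. In particular $w\le C_{R,t_1}$ at some point of
$[t_1/2,t_1]$. By \eqref{Gal} and Lemma \ref{LemB},
$$
\tfrac12w'+\nu\norm{\Lambda Y_N}_{1-\sigma}^2
\le C_R\,w\norm{\Lambda Y_N}_{1-\sigma},
$$
so that $(\log w)'\le C_Rw$. Integrating from that point gives the second estimate.
\end{proof}

The next lemma is a form of the classical weak--strong uniqueness argument.

\begin{Lemma}\label{LemWS}
Let $t_0$ be an energy time, $t>t_0$ and $M>0$. Then
$$
1_{\{\sup_{[t_0,t]}\norm{X_N}\le M\}}\abs{X_N(t)-X(t)}\to0
\qquad\text{as }N\to\infty .
$$
\end{Lemma}

\begin{proof}
Let $D=Y-Y_N$. We combine \eqref{energy}, the equation for $Y$ tested against the
finite dimensional $C^1$ function $Y_N$, and \eqref{Gal}. For $t_0\le t'\le t$, this
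gives
$$
\tfrac12\abs{D(t')}^2+\nu\int_{t_0}^{t'}\norm D^2dr
\le\tfrac12\abs{P_N^\perp Y(t_0)}^2+\int_{t_0}^{t'}\big(R_N-B(D,X_N),D\big)dr,
$$
where
$$
R_N=P_N^\perp\big(f-B(X_N,X_N)\big)-B(X,P_N^\perp Z)-B(P_N^\perp Z,X_N).
$$
Assume that $\norm{X_N}\le M$ on $[t_0,t]$. We have
$$
\norm{B(x,y)}_{-1/2}\le C\norm x\norm y,\qquad
\norm{B(x,y)}_{-1}\le C\abs x\norm y_{3/2}.
$$
Since $\abs X$ and $\norm Z_2$ are bounded on $[t_0,t]$, it follows that
$\norm{R_N}_{-1}\le CN^{-1/2}$, with a constant which depends on $M$ and on the
path. Finally, $|(B(D,X_N),D)|\le CM\abs D^{1/2}\norm D^{3/2}$. The Young and
Gronwall inequalities give
$$
\abs{D(t)}^2\le C\big(|P_N^\perp Y(t_0)|^2+N^{-1}\big).
$$
Since $X-X_N=D+P_N^\perp Z$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThReg}}

Fix a path. Let $\mathcal O$ be the open set of positive times which have a
neighbourhood on which $\norm{\Lambda X}_{-\sigma}$ is bounded. Almost every $t_0$
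is an energy time such that $Y(t_0)\in H^1$. For such a $t_0$, Lemmas \ref{LemG}
and \ref{LemWS} and the lower semicontinuity of the norm show that
$(t_0,t_0+T)\subset\mathcal O$ for some $T>0$.

So $t_0$ either belongs to $\mathcal O$ or is the left endpoint of one of its
countably many components. Hence $\mathcal O$ has full measure.

The function $t\mapsto\norm{\Lambda X(t)}_{-\sigma}$ is lower semicontinuous, so its
supremum over an open interval can be computed on rational times. The relation
$t\in\mathcal O$ is therefore jointly measurable, and we conclude by Fubini's
theorem. \qed

\section{Equivalence with the Gaussian measure}

\subsection{Statement of the result}

\begin{Theorem}\label{ThEq}
Assume that Hypothesis \ref{Hyp} holds with $\beta<1/2$, which includes case
{\rm(a)}. Let $X$ be a Leray--Hopf solution. Then $\mu_t$ is equivalent to $\gamma$
at every regular time, and hence for almost every $t>0$. In particular, the law of
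every stationary Leray--Hopf solution is equivalent to $\gamma$.
\end{Theorem}

Several properties of $\mu$ follow at once. It has full support in $H$. Each of its
finite dimensional projections has a density which is positive almost everywhere.
Its null sets do not depend on $f$. Finally, an event which depends only on
$P_N^\perp x$ for every $N$ has probability $0$ or $1$.

Part of the proof survives beyond the threshold.

\begin{Corollary}\label{CorEq}
Assume only Hypothesis \ref{Hyp}. Let $X$ and $X'$ be two Leray--Hopf solutions,
and let $t$ and $t'$ be regular times for $X$ and $X'$ respectively. Then $X(t)$
and $X'(t')$ have equivalent laws. In particular, all the stationary laws are
equivalent to one another.
\end{Corollary}

\subsection{Coupling with the twisted equation}

We consider on $P_NH$ the equation
\begin{equation}\label{SDE}
d\xi+\big(\nu A\xi+F(\xi)\big)dt=\sqrt{2\nu A}\,P_N\,dW,
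\end{equation}
where $F$ is one of
$$
F_0(\xi)=P_N\widetilde\B(\xi,\xi),\qquad
F_1(\xi)=P_N\big(\B(\xi,\xi)-\Lambda f\big).
$$
For $F=F_1$, this is the equation satisfied by $\Lambda X_N$.

For $F=F_0$, we have $(F_0(\xi),\xi)=0$, so solutions are global. Moreover
$\operatorname{div}F_0=0$ on $P_NH$. Indeed, by \eqref{defB}, the diagonal blocks of
the Jacobian of $F_0$ in Fourier variables only involve the zero mode of $\xi$,
which vanishes. Thus the field $F_0$ preserves the standard Gaussian measure of
$P_NH$, as does the linear part of \eqref{SDE}. This measure is therefore invariant
for \eqref{SDE} with $F=F_0$. It is the image of $\gamma$ under $\Lambda P_N$.

\begin{Lemma}\label{LemC}
Let $F,F'\in\{F_0,F_1\}$, and assume that $F=F'$ or that $\beta<1/2$. Given
$M\ge1$ and $\eps\in(0,1/2]$, there exist $\tau_0\in(0,1]$ and, for each
$\tau\in(0,\tau_0]$, a constant $C$, with the following property for all $N$.

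Let $\xi$ and $\xi'$ solve \eqref{SDE} with $F$ and $F'$ respectively. Assume that
each initial datum is independent of the driving noise and has an $H^{-\sigma}$
norm at most $M$ with probability at least $1-\eps$. Then
\begin{equation}\label{stay}
\P\Big(\sup_{[0,\tau]}\norm\xi_{-\sigma}\le3M\Big)\ge1-2\eps
\end{equation}
and, for every Borel function $\varphi:P_NH\to[0,1]$,
\begin{equation}\label{compare}
\E\,\varphi(\xi(\tau))\le2\eps+C\Big(\E\Big[\varphi(\xi'(\tau))\,
1_{\{\sup_{[0,\tau]}\norm{\xi'}_{-\sigma}\le7M\}}\Big]\Big)^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
We first take deterministic initial data in the ball of radius $M$ of
$H^{-\sigma}$. We use repeatedly that the norm of $e^{-\nu tA}$ from $H^{m-2a}$ to
$H^m$ is at most $Ct^{-a}$, for $a\ge0$.

\smallskip
\noindent\emph{Step 1: a local bound.}
Let $\mathcal E=\{\sup_{[0,\tau]}\norm{\Lambda Z}_{-\sigma}\le1\}$. For $\tau$ small
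we have $\P(\mathcal E)\ge1-\eps$, by continuity. On $\mathcal E$, Duhamel's formula
and Lemma \ref{LemB} give
$$
\norm{\xi(t)}_{-\sigma}\le M+1+C\sqrt\tau\Big(1+\sup_{[0,t]}\norm\xi_{-\sigma}^2\Big).
$$
If $\tau_0$ is small, a continuity argument shows that
$\sup_{[0,\tau]}\norm\xi_{-\sigma}\le3M$ on $\mathcal E$.

\smallskip
\noindent\emph{Step 2: the feedback.}
Define the stopping time
$\tau^*=\tau\wedge\inf\{t:\norm{\xi(t)}_{-\sigma}>3M\}$. For $t<\tau^*$, let $\eta$
solve the ordinary differential equation
$$
\eta'+\nu A\eta+\frac{\eta}{\tau-t}=G_1+G_2,\qquad \eta(0)=\xi'(0)-\xi(0),
$$
where
$$
G_1=F(\xi)-F'(\xi),\qquad G_2=F'(\xi)-F'(\xi+\eta).
$$
The process $\chi=\eta/(\tau-t)$ is adapted and satisfies
\begin{equation}\label{chi}
\chi(t)=\frac1\tau e^{-\nu tA}\eta(0)
+\int_0^te^{-\nu(t-r)A}\,\frac{G_1(r)+G_2(r)}{\tau-r}\,dr .
\end{equation}
We claim that
\begin{equation}\label{etabound}
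\norm{\eta(t)}_{-\sigma}\le4M\Big(\frac{\tau-t}\tau\Big)^{1/2}
\qquad\text{for }t<\tau^* .
\end{equation}
As long as this holds, Lemma \ref{LemB} gives
\begin{equation}\label{G}
\norm{G_1(r)}_{-\sigma-\theta}\le C_M,\qquad
\norm{G_2(r)}_{-\sigma-1}\le C_M\Big(\frac{\tau-r}\tau\Big)^{1/2}.
\end{equation}
Since $\tau-r\ge\max(\tau-t,t-r)$ for $r\le t$, we have, whenever $0\le c\le b$ and
$a+b-c<1$,
\begin{equation}\label{integral}
\int_0^t(t-r)^{-a}(\tau-r)^{-b}\,dr\le C(\tau-t)^{-c}\,\tau^{1-a-b+c}.
\end{equation}
We estimate \eqref{chi} in $H^{-\sigma}$. We use \eqref{integral} with
$(a,b,c)=(\frac\theta2,1,\frac12)$ for $G_1$ and with
$(a,b,c)=(\frac12,\frac12,\frac12)$ for $G_2$. We obtain
$$
\norm{\eta(t)}_{-\sigma}
\le\Big(2M+C_M\big(\tau^{1-\theta/2}+\tau^{1/2}\big)\Big)
\Big(\frac{\tau-t}\tau\Big)^{1/2}.
$$
For $\tau_0$ small, the first factor is at most $3M$. By continuity, $\eta$ exists
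on $[0,\tau^*)$ and satisfies \eqref{etabound}.

\smallskip
\noindent\emph{Step 3: the cost of the feedback.}
If $F\ne F'$, then $\beta<1/2$, and \eqref{exponents} allows us to choose
$$
\frac{\sigma+\theta-1}2<c<\frac12 .
$$
If $F=F'$, then $G_1=0$, and we only require $\frac{\sigma-1}2<c<\frac12$.

We now estimate \eqref{chi} in $H^{-1}$. We use \eqref{G}, and \eqref{integral} with
$(a,b)=(\frac{\sigma+\theta-1}2,1)$ for $G_1$ and $(a,b)=(\frac\sigma2,\frac12)$ for
$G_2$. This gives
$$
\norm{\chi(t)}_{-1}\le C_{M,\tau}\big(t^{-c}+(\tau-t)^{-c}\big).
$$
Hence the adapted process $h=-(2\nu A)^{-1/2}\chi\,1_{\{t<\tau^*\}}$ satisfies
$\int_0^\tau\abs h^2dt\le C_*$, where $C_*$ is deterministic and depends only on
$M$ and $\tau$.

\smallskip
\noindent\emph{Step 4: the change of measure.}
Let $\xi^*$ solve \eqref{SDE} with $F'$, with initial datum $\xi'(0)$, and with $W$
replaced by $W+\int_0^\cdot h\,dt$. By pathwise uniqueness, $\xi^*=\xi+\eta$ on
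$[0,\tau^*)$. On $\mathcal E$ we have $\tau^*=\tau$. There, \eqref{etabound} shows
that
$$
\xi^*(\tau)=\xi(\tau),\qquad \sup_{[0,\tau]}\norm{\xi^*}_{-\sigma}\le7M .
$$
Set
$$
\mathcal D=\exp\Big(-\int_0^\tau(h,dW)-\frac12\int_0^\tau\abs h^2dt\Big).
$$
By Girsanov's theorem, $\xi^*$ has the law of $\xi'$ under $\mathcal D\,\P$.
Moreover $\E\,\mathcal D^{-1}\le e^{C_*}$. The Cauchy--Schwarz inequality gives
$$
\E\,\varphi(\xi(\tau))\le\eps+e^{C_*/2}\Big(\E\Big[\varphi(\xi'(\tau))\,
1_{\{\sup_{[0,\tau]}\norm{\xi'}_{-\sigma}\le7M\}}\Big]\Big)^{1/2}.
$$

Finally, let the initial data be random. In the last inequality, take the infimum
over $\xi'(0)$ in the ball. The law of $\xi'(0)$ gives the ball a mass at least
$1/2$, so the infimum of the expectation is at most twice its average under this
law. Integrating with respect to the law of $\xi(0)$ gives \eqref{compare}.
Step 1 gives \eqref{stay}.
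\end{proof}

\subsection{Proof of Theorem \ref{ThEq}}\label{SecEq}

Let $t$ be regular and $\eps\in(0,1/2]$. Choose $M\ge1$ and $\delta\in(0,t)$ such
that
$$
\P\Big(\sup_{[t-\delta,t]}\norm{\Lambda X}_{-\sigma}\le M\Big)\ge1-\eps,\qquad
\gamma\big(\norm{\Lambda x}_{-\sigma}\le M\big)\ge1-\eps .
$$
Choose $0<\tau\le\min(\delta,\tau_0)$ such that $t_0=t-\tau$ is almost surely an
energy time.

Let $X_N$ be the Galerkin approximation from time $t_0$. The process
$\Lambda X_N(t_0+\cdot)$ solves \eqref{SDE} with $F_1$. Its initial datum is
$\mathcal F_{t_0}$--measurable, hence independent of the later increments of $W$. We
compare it with the stationary Gaussian solution of \eqref{SDE} with $F_0$. Lemma
\ref{LemC} applies to these two processes in both orders. For a continuous function
$\varphi:H\to[0,1]$, it gives
\begin{align}
\E\,\varphi(X_N(t))&\le2\eps+C\Big(\int\varphi(P_Nx)\,d\gamma(x)\Big)^{1/2},
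\label{one}\\
\int\varphi(P_Nx)\,d\gamma(x)&\le2\eps+C\Big(\E\Big[\varphi(X_N(t))\,
1_{\{\sup_{[t_0,t]}\norm{\Lambda X_N}_{-\sigma}\le7M\}}\Big]\Big)^{1/2}.
\label{two}
\end{align}

Recall that $\norm x\le C\norm{\Lambda x}_{-\sigma}$. By Lemma \ref{LemWS} and
dominated convergence, the upper limit of the expectation in \eqref{two} is at most
$\int\varphi\,d\mu_t$. By the same lemma and \eqref{stay}, the lower limit of the
left-hand side of \eqref{one} is at least $\int\varphi\,d\mu_t-2\eps$. Therefore
$$
\int\varphi\,d\mu_t\le4\eps+C\Big(\int\varphi\,d\gamma\Big)^{1/2},\qquad
\int\varphi\,d\gamma\le2\eps+C\Big(\int\varphi\,d\mu_t\Big)^{1/2},
$$
where $C$ does not depend on $\varphi$.

By approximation in $L^1(\mu_t+\gamma)$, both inequalities extend to indicators of
Borel sets. Since $\eps$ is arbitrary, $\mu_t$ and $\gamma$ have the same null
sets. The remaining assertions follow from Theorem \ref{ThReg}. \qed

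\subsection{Proof of Corollary \ref{CorEq}}

Given $\eps$, choose $M$ and $\delta$ as in Subsection \ref{SecEq} for both
$(X,t)$ and $(X',t')$. Choose $\tau\le\min(\delta,\tau_0)$ such that $t-\tau$ and
$t'-\tau$ are almost surely energy times for $X$ and $X'$ respectively. We apply
Lemma \ref{LemC} with $F=F'=F_1$ to the two Galerkin approximations; this requires
no restriction on $\beta$. Passing to the limit on the left as in \eqref{one}, and
on the right as in \eqref{two}, we get
$$
\E\,\varphi(X(t))\le4\eps+C\big(\E\,\varphi(X'(t'))\big)^{1/2}.
$$
We conclude as before, and then exchange $X$ and $X'$. \qed

\section{Singularity}

\subsection{Statement of the result}

For a fixed frequency $p$ and $K>4|p|$, we define the $\mathbb C^3$--valued
quadratic form
$$
S_{p,K}(\xi)=\sum_{4|p|\le|k|\le K}c_k\,\big(\xi_{k+p}\cdot\overline{\xi_k}\big),
\qquad c_k=\frac{(p\cdot k)\,k}{|k|^{3+\beta}} .
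$$

\begin{Theorem}\label{ThSing}
Assume that Hypothesis \ref{Hyp}{\rm(b)} holds with $1/2\le\beta<1$. Let $X$ be a
Leray--Hopf solution and $t$ a regular time. Then, for every $p$,
\begin{equation}\label{recover}
X_p(t)=\lim_{K\to\infty}\ \frac{15\,\nu\,i}{8\pi\alpha\beta|p|^2}\;
\frac{S_{p,K}(\Lambda X(t))}{\log K}\qquad\text{in probability},
\end{equation}
where $X_p(t)$ is the Fourier coefficient of $X(t)$ at $p$. Moreover, $\mu_t$ and
$\gamma$ are mutually singular. In particular, the law of every stationary
Leray--Hopf solution is singular with respect to $\gamma$.
\end{Theorem}

The limit in \eqref{recover} is unchanged if finitely many modes are removed. So,
for every $N$, the field $X(t)$ is almost surely a measurable function of
$P_N^\perp X(t)$. This is the opposite of the zero--one law which holds for
$\beta<1/2$.

The value of the threshold can be guessed as follows. The strain moves wave vectors
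across a spectrum whose logarithmic slope is of order $|k|^\beta$, while the
viscosity restores equilibrium at the rate $\nu|k|^2$. This changes the local
variance at frequency $k$ by a relative amount of order $|k|^{\beta-2}$. These
amounts are square summable over $\Z^3$ exactly when $\beta<1/2$.

\subsection{Expansion of the high modes}

We set $\xi=\Lambda X$, $\eta=\xi-\zeta$ and $\eps=1/20$. We define
$$
\lambda(k,j)=\frac{\Lambda(k)}{\Lambda(j)\Lambda(k-j)}\ \text{ if }|j|\le\frac{|k|}2,
\qquad \lambda(k,j)=0\ \text{ otherwise},
$$
and
$$
I(k,l)=\int_0^te^{-\nu|k|^2(t-r)}\,\pi_k\zeta_l(r)\,dr .
$$
We use \eqref{weight} with the exponent $10$. In particular
$\lambda(k,j)\le C|j|^{-10}$.

\begin{Lemma}\label{LemExp}
Almost surely, with random constants independent of $k$, we have
$|\xi_k(t)|\le C|k|^\eps$, $|\eta_k(t)|\le C|k|^{\eps-1}$ and
\begin{equation}\label{expansion}
\eta_k(t)=-i\sum_j\lambda(k,j)\,\big(\xi_j(t)\cdot k\big)\,I(k,k-j)
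+O\big(|k|^{\eps-5/3}\big).
\end{equation}
\end{Lemma}

\begin{proof}
Write $\B_k$ for the Fourier coefficients of $\B(\xi,\xi)$. Since $\Lambda f\in H$,
\begin{equation}\label{etak}
\eta_k'+\nu|k|^2\eta_k=-\B_k+O(1).
\end{equation}
Suppose that $|\xi_k|\le C|k|^a$ on an interval ending at $t$, where
$\eps\le a\le2$. With $n=\min(|j|,|l|)$, \eqref{weight} gives
$$
|\B_k|\le C|k|\sum_{j+l=k}n^{-10}\,n^a(n+|k|)^a\le C|k|^{a+1}.
$$
By \eqref{etak} and \eqref{zeta}, on the second half of the interval we then have
$$
|\eta_k|\le C|k|^{a-1},\qquad |\xi_k|\le C|k|^{\max(a-1,\eps)}.
$$
Since $t$ is regular, we may start with $a=2$ and continue with $a=1$ and $a=\eps$.
We obtain a random interval $J$, ending at $t$, on which
\begin{equation}\label{onJ}
|\xi_k|\le C|k|^\eps,\qquad |\eta_k|\le C|k|^{\eps-1},\qquad
|\B_k|\le C|k|^{1+\eps}.
\end{equation}

The $C^{1/3}([0,t])$ norms of the Fourier modes of $W$ have uniformly bounded fourth
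moments. Since $\sum|j|^{-4}<\infty$, they are almost surely $O(|j|)$. The equation
for $\xi_j$ and \eqref{onJ} then give
\begin{equation}\label{holder}
|\xi_j(t)-\xi_j(r)|\le C|j|^3(t-r)^{1/3},\qquad r\in J .
\end{equation}

We now split the sum which defines $\B_k(r)$. If $|j|>|k|/2$, then $|l|\le3n$. These
terms contribute at most
$$
C\sum_{j+l=k}n^{-9}\,n^\eps(n+|k|)^\eps\le C|k|^\eps .
$$
In the other terms, we replace $\xi_{k-j}(r)$ by $\zeta_{k-j}(r)$ using \eqref{onJ},
and $\xi_j(r)$ by $\xi_j(t)$ using \eqref{holder}. For $r\in J$ we obtain
$$
\B_k(r)=i\sum_j\lambda(k,j)\big(\xi_j(t)\cdot k\big)\pi_k\zeta_{k-j}(r)
+O\big(|k|^\eps+|k|^{1+\eps}(t-r)^{1/3}\big).
$$
We insert this in Duhamel's formula for \eqref{etak} on $J$. The error terms give
$O(|k|^{\eps-2}+|k|^{1+\eps-8/3})$. The contribution of the left endpoint of $J$ is
exponentially small in $|k|^2$. By \eqref{zeta}, so is the error made by extending
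the integral of the main term to $[0,t]$. This proves \eqref{expansion}.
\end{proof}

\subsection{Proof of Theorem \ref{ThSing}}

We fix $p$, and constants may depend on it. Unless otherwise stated, processes are
evaluated at time $t$, and sums over $k$ run over $4|p|\le|k|\le K$. Since
$\beta\ge1/2$, we have $|c_k|\le C|k|^{-3/2}$.

The terms of $S_{p,K}(\zeta)$ are centered, by \eqref{cov}. Each of them involves
two Fourier modes of $\zeta$, so it is independent of all but at most eight terms of
the sum. Hence
\begin{equation}\label{null}
\E\abs{S_{p,K}(\zeta)}^2\le C\sum_k|c_k|^2\le C\log K .
\end{equation}

We expand $S_{p,K}(\zeta+\eta)$, and we use \eqref{expansion} in the two terms
which are linear in $\eta$. By Lemma \ref{LemExp} and \eqref{zeta}, the remainders
and the term which is quadratic in $\eta$ are bounded by
$$
C\sum_k|k|^{-\frac32+2\eps-\frac53}.
$$
This sum is bounded uniformly in $K$, because the exponent is less than $-3$. Using
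$\overline{\xi_{-j}}=\xi_j$, we get
\begin{equation}\label{split}
S_{p,K}(\xi)=S_{p,K}(\zeta)+\sum_jU_j\,\xi_j+O(1),
\end{equation}
where $U_j$ is the random matrix
\begin{align*}
U_j=&-i\sum_k\lambda(k+p,j)\,\big(I(k+p,k+p-j)\cdot\overline{\zeta_k}\big)\;
c_k\otimes(k+p)\\
&+i\sum_k\lambda(k,-j)\,\big(\zeta_{k+p}\cdot\overline{I(k,k+j)}\big)\;c_k\otimes k .
\end{align*}
These matrices depend only on the Gaussian process $\zeta$.

We have $\norm{I(k,l)}_{L^4(\P)}\le C|k|^{-2}$. So each term of the two sums has an
$L^2(\P)$ norm at most $C|j|^{-10}|k|^{-5/2}$. It is again independent of all but at
most eight terms of its sum. Therefore
$$
\E\abs{U_j-\E U_j}^2\le C|j|^{-20},
$$
uniformly in $K$. It follows that $\sum_j|j|^\eps\abs{U_j-\E U_j}$ is bounded in
$L^1(\P)$. Since $\sup_j|j|^{-\eps}|\xi_j|$ is almost surely finite, we may replace
$U_j$ by $\E U_j$ in \eqref{split}, at the cost of a term which is bounded in
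probability.

By \eqref{cov}, $\E U_j=0$ unless $j=p$. For $j=p$, both scalar products in $U_j$
have the expectation
$$
m_k=\operatorname{tr}(\pi_{k+p}\pi_k)\int_0^te^{-\nu(|k+p|^2+|k|^2)r}\,dr
=\frac{1+o(1)}{\nu|k|^2}\qquad\text{as }|k|\to\infty .
$$
Since $\xi_p=\Lambda(p)X_p$ and $p\cdot X_p=0$, we find
$$
(\E U_p)\,\xi_p=-i\sum_km_k
\left(\frac{\Lambda(k+p)}{\Lambda(k)}-\frac{\Lambda(k)}{\Lambda(k+p)}\right)
(k\cdot X_p)\,c_k .
$$
We have
$$
\log\Lambda(k+p)-\log\Lambda(k)=\alpha\beta|k|^{\beta-2}(p\cdot k)+O(|k|^{-1}).
$$
As $0<\beta<1$, the bracket above is
$2\alpha\beta|k|^{\beta-2}(p\cdot k)+o(|k|^{\beta-1})$. Hence
$$
(\E U_p)\,\xi_p=-\frac{2i\alpha\beta}\nu\sum_k
\frac{(p\cdot k)^2(k\cdot X_p)\,k}{|k|^7}+o(\log K).
$$
The summand is homogeneous of degree $-3$ in $k$, and
$$
\int_{S^2}(p\cdot e)^2(e\cdot X_p)\,e\;de=\frac{4\pi}{15}|p|^2X_p .
$$
Comparing the sum with an integral, we obtain
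$$
(\E U_p)\,\xi_p=-\frac{8\pi i\alpha\beta}{15\,\nu}|p|^2X_p\,\log K+o(\log K).
$$
Together with \eqref{null} and \eqref{split}, this proves \eqref{recover}.

It remains to prove the singularity. Under $\gamma$, the field $\Lambda x$ has the
law of $\zeta(t)$. By \eqref{null}, $S_{p,K}(\Lambda x)/\log K$ tends to $0$ in
$L^2(\gamma)$. Choose a sequence $K_n\to\infty$ along which this convergence and
\eqref{recover} both hold almost surely, and set
$$
\Gamma=\left\{x\in H\ \left|\ x_p=\lim_{n\to\infty}
\frac{15\,\nu\,i}{8\pi\alpha\beta|p|^2}\,
\frac{S_{p,K_n}(\Lambda x)}{\log K_n}\right.\right\}.
$$
Then $\mu_t(\Gamma)=1$, whereas $\gamma(\Gamma)\le\gamma(x_p=0)=0$. The assertion on
stationary solutions follows from Theorem \ref{ThReg}. \qed

\end{document}
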